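\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\rd{\mathrm{d}}
\def\rK{\mathrm{K}}
\def\rE{\mathrm{E}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\erf}{\mathrm{erf}}

\begin{document}

\title{\bf On the Coefficient in the Area--Load Law for Randomly Rough Elastic Contact}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The real area of contact between an elastic solid and a randomly rough surface is expected to be proportional to the load, but the two standard theories disagree about the coefficient $\kappa$. The asperity model of \citet{bgt} gives $\kappa=\sqrt{2\pi}$, the diffusion theory of \citet{persson} gives $\kappa=\sqrt{8/\pi}$, and most simulations fall in between. We prove that both values are exact for the full elastic contact problem, in different limits. For every fixed smooth isotropic Gaussian surface, $\kappa\to\sqrt{2\pi}$ as the load vanishes, and the contact pressure has a limiting Rayleigh law. We also find the limit for anisotropic surfaces. If instead every octave of the spectrum makes a small relative contribution to the slope, Persson's formulas for the area and the pressure distribution hold with vanishing relative error. For self-affine surfaces with Hurst exponent close to one, it follows that the small-load limit and the fractal limit do not commute.
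\end{abstract}

\section{Introduction}
\label{sec:1}

Two rough solids pressed together touch on only a fraction $A$ of their nominal interface. This fraction governs friction, wear and the conduction of heat and current. In the standard model, an elastic half-space with contact modulus $E^*$ is pressed at mean pressure $p$, without friction or adhesion, against a rigid surface whose height $h$ is a stationary Gaussian field on $\R^2$. Writing $g^2=\E|\nabla h|^2$ for the mean square slope, one expects $A\approx\kappa p/(E^*g)$ at small loads. The problem is to find the dimensionless coefficient $\kappa$.

The classical approach, following \citet{archard} and \citet{gw}, replaces the surface by paraboloidal summits that do not interact. In this way \citet{bgt} obtained $\kappa=\sqrt{2\pi}\approx2.51$, and \citet{bgk} treated anisotropic surfaces. The neglected interaction, however, decays only like the inverse distance. \citet{persson} proposed a different theory, in which the local pressure diffuses as shorter wavelengths are added and is absorbed at zero. It gives $\kappa=\sqrt{8/\pi}\approx1.60$. Its diffusion coefficient is computed under full contact, and its use in partial contact has been questioned \citep{manners,dapp}.

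Much numerical work has tried to decide between the two values. \citet{hyun} found a coefficient between them. \citet{prodanov} extrapolated to a value near $2$ for self-affine surfaces, and recorded that there was no consensus on the small-load value. \citet{yastrebov15} observed that the relation remains nonlinear at the smallest loads they could simulate, which prevented them from evaluating the limit. \citet{yastrebov17} studied the dependence on the breadth of the spectrum. Even within asperity models the limit is approached very slowly \citep{carbone}. Approximate theories continue to be developed \citep{zhou}. On the mathematical side, the contact equations form an obstacle problem for the half-Laplacian, whose regularity theory is well established \citep{silvestre}.

To our knowledge, neither coefficient has been derived from these equations. We derive both. For a fixed isotropic surface, we show that the small-load limit exists and equals the value of Bush, Gibson and Thomas, with all elastic interactions retained. We then give a condition on the spectrum under which Persson's theory is asymptotically exact, uniformly over the loads that satisfy it. The physical pictures behind the two limits, isolated Hertzian summits and a sequence of small refinements of the surface, belong to the works cited above. Our contribution is to prove them and to identify regimes in which they apply.

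Section~\ref{sec:2} defines the model and lists the conditions. Section~\ref{sec:3} treats the small-load limit, and Section~\ref{sec:4} treats broad spectra. Section~\ref{sec:5} applies both results to self-affine surfaces, and Section~\ref{sec:6} describes what remains open. The proofs of the theorems follow in the Supplementary Material.

\section{Preliminaries and Technicalities}
\label{sec:2}

\subsection{The Elastic Contact Model}

Choose the unit of pressure so that $E^*=2$, and let $\Lambda=(-\Delta)^{1/2}$ on $\R^2$. The height $u$ of the deformed elastic surface, the gap $w$ and the contact pressure $\sigma$ satisfy \citep{johnson}
\begin{equation}
w=u-h\ge0,\qquad \sigma=p+\Lambda u\ge0,\qquad \sigma w=0.
\label{e:1}
\end{equation}
Let $X$ be the planar Cauchy process started at $0$, whose generator is $-\Lambda$, and write $\E_X$ for expectation over $X$ alone. Its semigroup $P_t$ is convolution with $t(|x|^2+t^2)^{-3/2}/(2\pi)$. The solution of \eqref{e:1} is the least supersolution,
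\begin{equation}
u(x)=u[h](x)=\sup_\tau\E_X\left[h(x+X_\tau)-p\tau\right],
\label{e:2}
\end{equation}
where $\tau$ ranges over bounded stopping times. For $T>0$ put
\begin{equation*}
Y_T[h]=\frac{h-P_Th}{T},\qquad Y_0[h]=\Lambda h,\qquad Z_T=p+\frac{u-P_Tu}{T}.
\end{equation*}
Lemma~\ref{lem:1} shows that $Z_T$ is an average of $\sigma$ over the scale $T$. It also shows that $\sigma(x)=\lim_{T\to0}Z_T(x)$ defines the pressure at every point, and that $\E\sigma(0)=p$. We study
\begin{equation*}
\cC=\{w(0)=0\},\qquad A=\P(\cC),\qquad \kappa=\frac{2gA}{p}.
\end{equation*}
By stationarity, $A$ is the expected fraction of any region that is in contact.

\subsection{Asymptotic Regimes and Technical Conditions}

The field $h$ is centred, stationary and Gaussian, with covariance $R(x)=\int\cos(k^\top x)S(\rd k)$. We always assume
\begin{equation*}
S\ne0,\qquad S(\{0\})=0,\qquad \int(1+|k|)^6S(\rd k)<\infty. \tag{C1}
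\end{equation*}
Then $h$ has $C^2$ paths and $g^2=\int|k|^2S(\rd k)$. The moment condition holds whenever the spectrum has a short-wavelength cutoff.

In the first regime the law of $h$ is fixed and $p\to0$. Let $\Sigma$ be the covariance matrix of $\nabla h(0)$, with eigenvalues $s_1\le s_2$. We require
\begin{equation*}
s_1>0,\qquad R(x)\to0\quad\text{as }|x|\to\infty. \tag{C2}
\end{equation*}
No rate of decay is needed. Every isotropic field satisfying (C1) satisfies (C2), because then $R(x)=\int J_0(|k||x|)S(\rd k)$.

In the second regime $S$ and $p$ may both vary. Put $v(q)=p^2+\int_{|k|\le q}|k|^2S(\rd k)$. We require
\begin{equation*}
v(2q)\le(1+\epsilon)v(q)\quad\text{for all }q>0, \tag{C3}
\end{equation*}
and let $\epsilon\to0$. Thus each octave adds little to the mean square of the pressure that would be needed for full contact.

\section{The Small-Load Limit for a Fixed Surface}
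\label{sec:3}

Let $\rK(e)$ and $\rE(e)$ be the complete elliptic integrals of the first and second kind with modulus $e$. Let $e\in[0,1)$ be the eccentricity of the Hertzian contact ellipse for the curvature ratio $s_2/s_1$. It is $0$ if $s_1=s_2$, and otherwise solves
\begin{equation}
\frac{s_2}{s_1}=\frac{\rE(e)/(1-e^2)-\rK(e)}{\rK(e)-\rE(e)}.
\label{e:3}
\end{equation}

\begin{theorem}
\label{thm:1}
Assume (C1) and (C2). As $p\to0$,
\begin{equation*}
\kappa\to\left[\frac8\pi\,\rK(e)\rE(e)\right]^{1/2},\qquad
\P[\sigma(0)>s\mid\cC]\to\exp\left[-\frac{\rK(e)\rE(e)s^2}{2g^2}\right]\quad(s\ge0).
\end{equation*}
In particular, $\kappa\to\sqrt{2\pi}$ for every isotropic surface satisfying (C1).
\end{theorem}
\begin{proof}
See Part B of the Supplementary Material.
\end{proof}

Theorem~\ref{thm:1} shows that the area is asymptotically linear in the load, and that the coefficient depends on the spectrum only through $s_2/s_1$. By the Cauchy--Schwarz inequality, $\rK(e)\rE(e)\ge\pi^2/4$. Persson's formula therefore underestimates the limiting area by a factor of at least $\pi/2$ for every such surface.

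The proof uses the familiar description of a Gaussian field near a high point as a multiple of $R$ plus a residual \citep{lindgren}. We do not need to show that the displacement caused by distant contacts is small. It is enough that this displacement is nearly constant around a summit and nearly insensitive to the height of that summit. It then acts as a random threshold, which drops out of the answer because Gaussian overshoots are asymptotically memoryless.

\section{Exactness of the Diffusion Theory for Broad Spectra}
\label{sec:4}

Persson's theory predicts that $\sigma(0)$ is distributed as a Brownian motion started at $p$, absorbed at zero and observed at time $g^2$. With $\Phi$ the standard normal distribution function, put
\begin{equation*}
F_a(x,s)=\Phi\left(\frac{s+x}a\right)-\Phi\left(\frac{s-x}a\right).
\end{equation*}
The prediction is $\P[\sigma(0)>s]=F_g(p,s)$, with contact area $A_P=F_g(p,0)=\erf[p/(\sqrt2g)]$.

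\begin{theorem}
\label{thm:2}
There is a function $\vartheta$, with $\vartheta(\epsilon)\to0$ as $\epsilon\to0$, such that for all $S$ and $p>0$ satisfying (C1) and (C3),
\begin{equation*}
|A-A_P|+\sup_{s\ge0}\left|\P[\sigma(0)>s]-F_g(p,s)\right|\le\vartheta(\epsilon)A_P.
\end{equation*}
In particular, $\kappa\to\sqrt{8/\pi}$ whenever $\epsilon\to0$ and $p/g\to0$, at any relative speed.
\end{theorem}
\begin{proof}
See Part C of the Supplementary Material.
\end{proof}

Theorem~\ref{thm:2} needs neither isotropy nor gaps between the scales of roughness. Its error is relative to $A_P$, so it remains informative when the area is arbitrarily small. The proof bounds the pressure from above by an absorbed Brownian motion, up to a small error. The two have nearly the same mean, so they must be close. To keep the error from accumulating over the scales, we start the Brownian motion from the true pressure of a coarser surface.

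\section{An Application to Self-Affine Surfaces}
\label{sec:5}

The usual model in simulations is $S(\rd k)\propto|k|^{-2-2H}1(1\le|k|\le\zeta)\rd k$, with Hurst exponent $H\in(0,1)$ and magnification $\zeta>1$. Here $\kappa$ is a function of $H$, $\zeta$ and $p/g$. The limit $\zeta\to\infty$ at fixed $p/g$ is called the fractal limit.

\begin{corollary}
For all $H$ and $\zeta$, $\lim_{p/g\to0}\kappa=\sqrt{2\pi}$. On the other hand,
\begin{equation*}
\lim_{H\to1}\ \limsup_{p/g\to0}\ \limsup_{\zeta\to\infty}\left|\kappa-\sqrt{8/\pi}\right|=0.
\end{equation*}
Hence there is $H_0<1$ such that the small-load limit and the fractal limit do not commute for any $H\in(H_0,1)$.
\end{corollary}
\begin{proof}
The first claim is Theorem~\ref{thm:1}. Put $\alpha=2-2H$. On $[1,\zeta]$ we have $v(q)=p^2+g^2(q^\alpha-1)/(\zeta^\alpha-1)$, and $v$ is constant on either side of this interval. Once $\zeta^\alpha\ge1+g^2/p^2$, this expression is a nonnegative constant plus a positive multiple of $q^\alpha$. So (C3) holds with $\epsilon=2^\alpha-1$, and Theorem~\ref{thm:2} applies.
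\end{proof}

There is thus no single coefficient that is valid uniformly over Gaussian surfaces at small $p/g$. This agrees qualitatively with \citet{prodanov}, who note that narrow spectra give values near $\sqrt{2\pi}$ and find smaller values for broader spectra.

\section{Conclusion}
\label{sec:6}

We have determined the small-load coefficient for every smooth Gaussian surface with decaying correlations and a nondegenerate gradient. We have also shown that Persson's theory becomes exact when the slope accumulates slowly over the scales. The two competing constants are therefore both correct, in different limits of the same problem.

Two questions are left open. First, for a fixed $H<1$ we have not shown that $\kappa$ converges when the fractal limit is taken first. We locate its limit points only as $H\to1$, so the values near $2$ reported for moderate $H$ are neither confirmed nor contradicted. Second, we do not know whether $A_P\le A\le\sqrt{\pi/2}\,p/g$ for all isotropic spectra and all loads. Our theorems show that neither bound could be improved by a constant factor.

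\bigskip
\begin{center}
{\large\bf SUPPLEMENTARY MATERIAL}
\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

\subsection*{A. Two Lemmas and Their Proofs}

Let $B_r$ be the closed disc of radius $r$ about $0$, and put
\begin{equation*}
\omega(x)=\log(3+|x|),\qquad \|h\|_*=\sup_x\frac{|h(x)|+|\nabla h(x)|+|\nabla^2h(x)|}{\omega(x)}.
\end{equation*}
We use the following standard facts \citep{bogachev,bl}.
\begin{itemize}
\item[(G1)] Under (C1), $\|h\|_*$ is finite and has Gaussian tails.
\item[(G2)] If a functional $J(h)$ is $\varrho$-Lipschitz along the Cameron--Martin space, then $\E\exp[\lambda(J-\E J)]\le\exp(\lambda^2\varrho^2/2)$. An element $F$ of that space with norm at most $1$ satisfies $|\int F\rd\mu|^2\le\iint R(x-y)\mu(\rd x)\mu(\rd y)$ for every finite signed measure $\mu$. In particular $\sup|F|^2\le R(0)$. The function $R$ has norm $R(0)^{1/2}$.
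\item[(G3)] Conditioning $h$ on a convex event of positive probability does not increase the variance of a linear functional.
\end{itemize}
The kernels of $\int_0^\infty P_t\rd t$ and $\int_0^TP_t\rd t$ are
\begin{equation*}
G(x)=\frac1{2\pi|x|},\qquad G_T(x)=G(x)-\frac1{2\pi(|x|^2+T^2)^{1/2}}\le\frac{T^2}{4\pi|x|^3}.
\end{equation*}

\begin{lemma}
\label{lem:1}
Suppose that $\|h\|_*\le N$. Then $u$ is continuous and
\begin{equation}
|u(x)|\le N[\omega(x)+\log_+(N/p)+C].
\label{s:growth}
\end{equation}
The limit $\sigma(x)=\lim_{T\to0}Z_T(x)$ exists for every $x$, the equations \eqref{e:1} hold, and everywhere
\begin{equation}
Z_T=T^{-1}G_T*\sigma,\qquad 0\le\sigma\le(p+\Lambda h)_+1(w=0).
\label{s:basic}
\end{equation}
Under (C1), $\E\sigma(0)=\E Z_T(0)=p$.
\end{lemma}

\begin{proof}
We have $\omega(x+y)\le\omega(x)+\omega(y)$. By the scaling of $X$,
\begin{equation*}
\E_X\sup_t[\omega(X_t)-pt/N]\le\log_+(N/p)+C.
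\end{equation*}
Together with $u\ge h$, this gives \eqref{s:growth}. The same bound with $p/2$ in place of $p$ shows that $\E_X\tau$ and $\E_X\omega(X_\tau)$ are bounded for nearly optimal $\tau$, locally uniformly in $x$. Hence $u$ is locally Lipschitz.

By the theory of optimal stopping \citep{peskir}, $u(x+X_t)-pt$ is a supermartingale, and it is a martingale until $x+X_t$ enters $\{w=0\}$. So $Z_T\ge0$, and its distributional limit $\mu=p+\Lambda u$ is a nonnegative measure carried by $\{w=0\}$. Testing against a bump function gives $\mu(x+B_1)=O[\omega(x)]$. Mollifying $u$ gives $TZ_T=G_T*\mu$ almost everywhere. By lower semicontinuity, $TZ_T\ge G_T*\mu$ everywhere, so $Z_T(x)\ge cT^{-2}\mu(x+B_T)$.

Next, write
\begin{equation}
Z_T=p+Y_T[h]+\frac wT-\frac{P_Tw}T,\qquad
\frac{P_Tw(x)}T=\frac1{2\pi}\int\frac{w(x+y)\rd y}{(|y|^2+T^2)^{3/2}}.
\label{s:mono}
\end{equation}
The last expression is nonnegative and nonincreasing in $T$. At a point where $w=0$, it follows that $Z_T$ converges to a limit in $[0,p+\Lambda h]$. Thus $\mu$ has finite upper density at every point of its support, and is absolutely continuous. Since $G_T/T$ is an approximate identity, $Z_T$ tends to the density of $\mu$ almost everywhere, and to $0$ at every point where $w>0$. This proves the bound on $\sigma$. It makes $G_T*\sigma$ continuous, so the identity in \eqref{s:basic} holds everywhere.

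Under (C1), $u$ is stationary and integrable. Hence $\E Z_T(0)=p$, and \eqref{s:basic} gives $\E\sigma(0)=p$.
\end{proof}

The next lemma restates Hertz's solution in terms of the value and gradient of the obstacle at the origin. Put $\beta=2g^2/[\rK(e)\rE(e)]$.

\begin{lemma}
\label{lem:2}
There is a nonnegative quadratic form $Q$, depending only on $\Sigma$, with the following property. For $q(x)=c+b^\top x-\lambda x^\top\Sigma x/2$ with $\lambda>0$, there is a continuous, compactly supported $\sigma_q\ge0$ such that $U_q=G*\sigma_q\ge q$, with equality on the support of $\sigma_q$. Moreover,
\begin{equation*}
U_q(0)=c\iff\lambda c\ge Q(b),\qquad \sigma_q(0)^2=\beta[\lambda c-Q(b)]_+.
\end{equation*}
\end{lemma}

\begin{proof}
The paraboloid has its maximum $d=c+b^\top\Sigma^{-1}b/(2\lambda)$ at $x^0=\Sigma^{-1}b/\lambda$. Suppose that $d>0$. In the principal axes of $\Sigma$, Hertz's solution \citep[Section 4.2]{johnson} is
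\begin{equation*}
\sigma_q(x)=p_0\Big[1-\sum_{i=1}^2(x_i-x_i^0)^2/a_i^2\Big]_+^{1/2},
\end{equation*}
where $a_2^2=(1-e^2)a_1^2$, $d=p_0a_2\rK(e)/2$ and $\lambda g^2=p_0\rE(e)/a_2$. Its potential equals $q$ on the closed ellipse and exceeds $q$ outside it. These relations give $p_0^2=\beta\lambda d$, and show that $\lambda a_i^2/d$ depends only on $\Sigma$. Therefore
\begin{equation*}
p_0^2\Big[1-\sum_i(x_i^0)^2/a_i^2\Big]=\beta[\lambda c-Q(b)]
\end{equation*}
for a quadratic form $Q$. If $0$ lies on the boundary of the ellipse, then $Q(b)=\lambda c=\lambda U_q(0)>0$. So $Q\ge0$. If $d\le0$, take $\sigma_q=0$. Both sides of the equivalence then say that $c=0$ and $b=0$.
\end{proof}

\subsection*{B. Proof of Theorem 1}

Replacing $h(x)$ by $ah(x/a)$ changes neither $\Sigma$ nor the joint law of $\sigma(0)$ and $1_{\cC}$. So we may assume $R(0)=1$. Constants in this part may depend on $S$. Put
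\begin{equation*}
m=\sqrt{2\log(1/p)},\qquad T=m^7,\qquad L=m^{19},\qquad \ell(x)=P_Tu(x)-pT\le u(x).
\end{equation*}
Write $h=h(0)R+\eta$. Then $\eta$ is independent of $h(0)$, and $\nabla\eta(0)=\nabla h(0)$. Define
\begin{equation*}
\xi=m[h(0)-\ell(0)],\qquad \cE=\{\xi\ge-1\}.
\end{equation*}
Since $\ell\le u$, we have $\cC\subset\cE$.

\medskip\noindent\emph{Step 1: the level $\ell$ is insensitive to the surface.}
We claim that $\ell(x)$ is $\varrho$-Lipschitz along the Cameron--Martin space, where $\varrho\to0$ as $p\to0$. By \eqref{e:2} and the Markov property, adding $F$ to $h$ changes $\ell(x)$ by at most $\E_X\sup_{t\ge T}|F(x+X_t)|$. Let $F$ have norm $1$. Choose measurably a point $y$ of the path after time $T$ that nearly attains the supremum, and let $y'$ be an independent copy. Applying (G2) to the law of $y$ weighted by the sign of $F$ gives $(\E_X|F(y)|)^2\le\E_X|R(y-y')|$.

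The function $\psi(x)=a(|x|^2+a^2)^{-1/2}$ satisfies $P_t\psi(x)=a[|x|^2+(a+t)^2]^{-1/2}\le\psi(x)$. By the maximal inequality for supermartingales, the path visits a given disc of radius $a$ after time $T$ with probability at most $\sqrt2a/T$. Taking $a=\sqrt T$, we may choose
\begin{equation*}
\varrho^2=\sqrt{2/T}+\sup_{|x|\ge\sqrt T}|R(x)|\to0.
\end{equation*}

\medskip\noindent\emph{Step 2: a good event.}
Fix a small $\epsilon>0$. Call an event negligible if its probability is $O(p^{1+c})$ for some $c>0$, which may depend on $\epsilon$. Let $\cE_\epsilon$ be the part of $\cE$ on which
\begin{equation}
\|h\|_*\le m^2,\quad \inf_{B_L}\ell\ge(1-\epsilon)m,\quad h(0)\le(1+\epsilon)m,\quad \|\eta\|_{C^2(B_L)}\le\epsilon m.
\label{s:good}
\end{equation}
We show that $\cE\setminus\cE_\epsilon$ is negligible. The first and third conditions fail only on negligible events, by Gaussian tails. Under the first, Lemma~\ref{lem:1} gives $|u|\le Cm^4\omega$ and $\sigma\le Cm^2\omega$. Differentiating the kernel of $P_T$ then gives
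\begin{equation}
|\nabla\ell|+|\nabla^2\ell|\le Cm^{-3}\log m\quad\text{on }B_{L+1}.
\label{s:flat}
\end{equation}

By Step 1 and (G2), $\P[|\ell(x)-\E\ell(0)|>\epsilon m/4]\le p^2$ for every $x$, once $p$ is small. The variable $u(0)-\ell(0)$ is nonnegative with mean $pT$, and $h\le u$. Hence
\begin{equation*}
\P[h(0)>\E\ell(0)+\epsilon m/4+1]\le pT+p^2.
\end{equation*}
As $h(0)$ is standard normal, this forces $\E\ell(0)\ge(1-\epsilon/2)m$ for small $p$. A union bound over $\mathbb Z^2\cap B_{L+1}$, together with \eqref{s:flat}, deals with the second condition.

Apply this conclusion with some $\epsilon'$ in place of $\epsilon$. It shows that $h(0)\ge(1-2\epsilon')m$ on $\cE$, apart from a negligible event. Covering $B_L$ by unit discs gives $\P(\|\eta\|_{C^2(B_L)}>\epsilon m)\le CL^2p^{c\epsilon^2}$, with $c$ independent of $\epsilon$. By independence, both happen with probability at most $CL^2p^{(1-2\epsilon')^2+c\epsilon^2}$. This is negligible when $\epsilon'$ is small, which deals with the fourth condition.

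Since $\sigma(0)\le p+C\|h\|_*$, we have $\E[\sigma(0);\mathcal D]\le Cm^2\P(\mathcal D)+O(p^2)$ for every event $\mathcal D$. Taking $\mathcal D=\cE$ gives $\P(\cE)\ge cp/m^2$. Consequently,
\begin{equation}
\P(\cE_\epsilon\mid\cE)\to1,\qquad \E[\sigma(0)1_{\cE\setminus\cE_\epsilon}\mid\cE]\to0.
\label{s:negl}
\end{equation}

\medskip\noindent\emph{Step 3: comparison with Hertz's solution.}
Fix $\alpha\in(0,1)$. Choose $r\le1$ such that $(1-\alpha/2)\Sigma\preceq-\nabla^2R\preceq(1+\alpha/2)\Sigma$ on $B_r$. If $R(x)=1$ for some $x\ne0$, then $R$ is periodic, contrary to (C2). So $\sup_{|x|\ge r}R(x)<1$. Take $\epsilon$ small in terms of $\alpha$ and $r$, and work on $\cE_\epsilon$ with $p$ small.

By \eqref{s:good}, $h<(1-\epsilon)m\le u$ for $r\le|x|\le L$, so $\sigma$ vanishes there. Put $U=G*(\sigma1_{B_r})$ and $V=u-U$. By \eqref{s:basic}, $u=\ell+G_T*\sigma$, and therefore
\begin{equation*}
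V=\ell-(G-G_T)*(\sigma1_{B_r})+G_T*(\sigma1_{\R^2\setminus B_L}).
\end{equation*}
In $C^2(B_1)$, the second term is $O(m^2/T)$ and the third is $O(m^2T^2L^{-1}\log L)$. With \eqref{s:flat}, this gives $\|V-\ell(0)\|_{C^2(B_1)}\le m^{-2}$.

Let $f=h-V$, $c=f(0)$ and $b=\nabla f(0)$. Then $U-f=w$, and
\begin{equation}
mc=\xi+O(m^{-1}),\qquad b=\nabla h(0)+O(m^{-2}).
\label{s:cb}
\end{equation}
Since $|h(0)/m-1|\le2\epsilon$, we have $(1-\alpha)m\Sigma\preceq-\nabla^2f\preceq(1+\alpha)m\Sigma$ on $B_r$. Hence $q_+\le f\le q_-$ on $B_r$, where
\begin{equation*}
q_\pm(x)=c+b^\top x-(1\pm\alpha)m\,x^\top\Sigma x/2.
\end{equation*}
Also $c\le3\epsilon m$ and $|b|\le2\epsilon m$. For small $\epsilon$, the set $\{q_+\ge0\}$, and with it the support of $\sigma_{q_+}$, lies in $B_r$.

We now use the domination principle \citep[Chapter I]{landkof}. It says that if $\nu,\nu'\ge0$ are bounded with compact support and $G*\nu\le G*\nu'$ on the support of $\nu$, then this inequality holds everywhere. On the support of $\sigma_{q_+}$ we have $U_{q_+}=q_+\le f\le U$. On the support of $\sigma1_{B_r}$ we have $U=f\le q_-\le U_{q_-}$. Thus $U_{q_+}\le U\le U_{q_-}$ on $\R^2$.

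All three potentials are at least $c$ at the origin, and $\cC$ occurs exactly when $U(0)=c$. The pressure at $0$ is recovered from each potential as $\lim_{t\to0}(U-P_tU)(0)/t$. So if two ordered potentials agree at $0$, the smaller one has the larger pressure there. By Lemma~\ref{lem:2}, on $\cE_\epsilon$,
\begin{equation}
\begin{gathered}
(1-\alpha)mc\ge Q(b)\ \Longrightarrow\ \cC\ \Longrightarrow\ (1+\alpha)mc\ge Q(b),\\
\beta[(1-\alpha)mc-Q(b)]_+\le\sigma(0)^2\le\beta[(1+\alpha)mc-Q(b)]_+.
\end{gathered}
\label{s:sandwich}
\end{equation}

\medskip\noindent\emph{Step 4: the limit law.}
Fix $\eta$ and regard $\xi$ as a function of $t=h(0)$. By Step 1, its difference quotients lie in $[(1-\varrho)m,(1+\varrho)m]$. So $\cE=\{t\ge t_1(\eta)\}$, where $\xi=-1$ at $t_1$. On $\cE_\epsilon$ we have $0\le t-t_1\le3\epsilon m$, and hence $|t_1/m-1|\le5\epsilon$. As $\epsilon$ is arbitrary, $t_1/m\to1$ in probability under $\P(\cdot\mid\cE)$. Given $\eta$ and $\cE$, the variable $t$ is a standard normal variable conditioned to exceed $t_1$. Therefore the conditional law of $\xi+1$ given $\eta$ converges in probability to the standard exponential law.

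By \eqref{e:2}, $\ell(0)$ is convex in $h$, so $\cE$ is a convex event. The reflection $h(x)\mapsto h(-x)$ preserves $\cE$ and the law of $h$, and reverses $\nabla h(0)$. Hence $\E[\nabla h(0)\mid\cE]=0$, and (G3) gives $\E[|\nabla h(0)|^2\mid\cE]\le g^2$.

It follows that every sequence $p\to0$ has a subsequence along which, given $\cE$, the pair $(\xi+1,\nabla h(0))$ converges in law to some $(\mathsf E,b_\infty)$. Here $\mathsf E$ is standard exponential and independent of $b_\infty$. Put $\mathsf M=\mathsf E-1-Q(b_\infty)$. This variable has no atom, and $\P(\mathsf M>0)>0$. Since $\alpha$ is arbitrary, \eqref{s:negl}--\eqref{s:sandwich} show that, given $\cE$,
\begin{equation*}
\left(\sigma(0)^2,1_{\cC}\right)\xrightarrow{d}\left(\beta\mathsf M_+,1(\mathsf M>0)\right).
\end{equation*}
Given $\mathsf M>0$, the variable $\mathsf M$ is standard exponential, whatever the law of $b_\infty$. So $\sigma(0)^2/\beta$ given $\cC$ converges to the standard exponential law. This is the second claim.

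For the first claim we need uniform integrability. On $\cE_\epsilon$ we have $\sigma(0)^2\le C(2+\xi)$ and $t_1\ge m/2$. The mean overshoot of $t$ above $t_1>0$ is at most $1/t_1$. Hence $\E[\sigma(0)^21_{\cE_\epsilon}\mid\cE]\le C$. Together with \eqref{s:negl}, this gives
\begin{equation*}
\frac pA=\E[\sigma(0)\mid\cC]\to\frac{\sqrt{\pi\beta}}2,\qquad
\kappa\to\frac{4g}{\sqrt{\pi\beta}}=\left[\frac8\pi\rK(e)\rE(e)\right]^{1/2}.
\end{equation*}
This proves Theorem~\ref{thm:1}.\qed

\subsection*{C. Proof of Theorem 2}

Dividing $h$ by $p$, we may take $p=1$. In this part $\epsilon$ is the constant in (C3) and is assumed small. Other constants are absolute unless stated otherwise. The quantities $w$, $\sigma$, $Z_T$ and $Y_T$ are evaluated at the origin.

Call $j\ge1$ admissible if $4^j<1+g^2$, and then put
\begin{equation*}
k_j=\inf\{q:v(q)\ge4^j\},\qquad \delta_j=2^j/k_j.
\end{equation*}
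By (C3), $4^j\le v(k_j)\le(1+\epsilon)4^j$ and $k_{j+1}\ge4k_j$, so $\delta_{j+1}\le\delta_j/2$. Summing (C3) over octaves gives
\begin{equation}
\int_{|k|>k_j}S(\rd k)\le4\epsilon\delta_j^2,\qquad \int_{|k|\le k_j}|k|^4S(\rd k)\le C\epsilon4^jk_j^2.
\label{s:octave}
\end{equation}
Let $h_j$ be the part of $h$ with frequencies $|k|\le k_j$, and let $u_j$, $w_j$, $\sigma_j$ solve its contact problem. Define
\begin{equation*}
\chi_j=\exp(-w_j/\delta_j),\qquad h_0=0,\qquad \chi_0=1,\qquad M_j=\max_{0\le i\le j}2^i\E\chi_i.
\end{equation*}

Let $j\ge1$, and let $h'$ be either $h$ or some $h_l$ with $l>j$. Primes will refer to the contact problem for $h'$. The field $f=h'-h_j$ is independent of $h_j$. For $T\ge0$ put
\begin{equation*}
N_T=f(0)-P_Tu'(0)+P_Tu_j(0),\qquad\text{so that}\qquad w'=w_j-N_0.
\end{equation*}
Given $h_j$, the mean of $N_T$ is at most $0$, because \eqref{e:2} is convex in $h$. By \eqref{e:2}, (G2) and \eqref{s:octave}, $N_T$ is $4\sqrt\epsilon\,\delta_j$-Lipschitz along the Cameron--Martin space of $f$. Therefore
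\begin{equation}
\E[\exp(\lambda N_T/\delta_j)\mid h_j]\le\exp(8\epsilon\lambda^2),\qquad \lambda\ge0.
\label{s:N}
\end{equation}

Let $1\le i\le j$, and let $J$ be a Gaussian linear functional of $h_i-h_{i-1}$. Then
\begin{equation}
\E(\chi_j|J|^r)\le C2^{-i}M_j(\Var J)^{r/2},\qquad r=1,2.
\label{s:block}
\end{equation}
For $i=1$ this is immediate. For $i\ge2$, take $N_0$ for the pair $(h_{i-1},h_j)$, so that $\chi_j\le\exp(-w_j/\delta_{i-1})=\chi_{i-1}\exp(N_0/\delta_{i-1})$. Condition on $h_{i-1}$ and apply the Cauchy--Schwarz inequality and \eqref{s:N}.

\begin{lemma}
\label{lem:3}
Let $j\ge1$ with $j+1$ admissible, and let $h'$ be $h_{j+1}$ or $h$. Put $a^2=\E|\nabla(h'-h_j)|^2$. On an enlarged probability space there are a standard Brownian motion $W$ independent of $h_j$, nonnegative $h_j$-measurable variables $z$ and $D$, and a nonnegative variable $\Delta$, such that
\begin{equation*}
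\E z=1,\quad \E z^2\le C2^jM_j,\quad \E(\chi_jD)\le C\epsilon^{1/4}M_j,\quad \E(\Delta^2\mid h_j)\le C\epsilon^{1/6}a^2.
\end{equation*}
Moreover, $\Gamma_t=z+D+\Delta+aW_t$ has the following properties.
\begin{itemize}
\item[(a)] If $w'=0$, then $\Gamma_t\ge0$ on $[0,1]$ and $\sigma'\le\Gamma_1$.
\item[(b)] If $h'=h_{j+1}$, then $\Gamma_t\ge-2\epsilon aw'/\delta_{j+1}$ on $[0,1/2]$.
\end{itemize}
The bounds and (a) also hold for $j=0$ and $h'=h$, with $z=1$, $D=0$ and constants depending on a lower bound for $g$.
\end{lemma}

\begin{proof}
We have $a^2\ge2\cdot4^j\ge v(k_j)$. Put $T_0=1/k_j$, and let $z$ be the value of $Z_{T_0}$ for the surface $h_j$. Then $z\ge0$ and $\E z=1$. By \eqref{s:basic}, $z$ is a spatial average of $\sigma_j$, and $\sigma_j\le|1+\Lambda h_j(0)|\chi_j^{1/2}$. Splitting $h_j$ into the blocks $h_i-h_{i-1}$ and using \eqref{s:block}, we get
\begin{equation*}
(\E z^2)^{1/2}\le(\E\sigma_j^2)^{1/2}\le1+C\sum_{i\le j}(2^iM_j)^{1/2}\le C(2^jM_j)^{1/2}.
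\end{equation*}

For $0<T\le T_0$, the monotonicity in \eqref{s:mono} and the inequality $h_j\le u_j$ give
\begin{equation}
\begin{split}
0\le Z'_T&\le1+\frac{h'(0)-P_{T_0}u'(0)}{T_0}+(Y_T-Y_{T_0})[h']+\frac{w'}T\\
&\le z+\frac{N_{T_0}}{T_0}+(Y_T-Y_{T_0})[h_j]+(Y_T-Y_{T_0})[f]+\frac{w'}T.
\end{split}
\label{s:master}
\end{equation}
If $w'=0$, this extends to $T=0$ with $Z'_0=\sigma'$ and without the last term.

Let $\nu$ be the probability measure $a^{-2}|k|^2S(\rd k)$ on the frequencies of $f$. By (C3), every octave has $\nu$-mass at most $C\epsilon$. Put $n=2\lceil\epsilon^{-1/4}\rceil$. For $1\le i<n$, let $1/T_i$ be the $(i/n)$-quantile of $|k|$ under $\nu$, and put $T_n=0$. Then $t_i=\nu(|k|\le1/T_i)$ lies in $[i/n,i/n+C\epsilon]$, and $t_n=1$. The parts of $\Lambda f(0)$ with frequencies $|k|\le1/T_i$ form a Gaussian sequence with independent increments. We may therefore write them as $aW_{t_i}$, for a Brownian motion $W$ independent of $h_j$.

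The Fourier multiplier of $Y_T$ is $|k|\theta(|k|T)$, where $\theta(x)=[1-\exp(-x)]/x$. Since $|\theta(x)-1(x\le1)|\le\min(x,1/x)$, a sum over octaves gives
\begin{equation*}
\Var\left\{(Y_{T_i}-Y_{T_0})[f]-aW_{t_i}\right\}\le C\epsilon a^2.
\end{equation*}
Define $D=\sum_{i=1}^n|(Y_{T_i}-Y_{T_0})[h_j]|$ and
\begin{equation*}
\Delta=\frac{(N_{T_0})_+}{T_0}+\max_{1\le i\le n}\left|(Y_{T_i}-Y_{T_0})[f]-aW_{t_i}\right|
+a\sup_{\substack{s,t\in[0,1]\\|s-t|\le2/n}}|W_s-W_t|.
\end{equation*}
By \eqref{s:N} and $\delta_j/T_0=2^j\le a$, we have $\E(\Delta^2\mid h_j)\le Ca^2(n\epsilon+n^{-2/3})\le C\epsilon^{1/6}a^2$.

For $T\le T_0$, the multiplier of $Y_T-Y_{T_0}$ lies in $[0,|k|^2T_0/2]$. By \eqref{s:octave}, the block $h_l-h_{l-1}$ contributes a variance of at most $C\epsilon4^l(k_l/k_j)^2$ to $(Y_T-Y_{T_0})[h_j]$. Hence \eqref{s:block} gives
\begin{equation*}
\E(\chi_jD)\le Cn\sqrt\epsilon\,M_j\sum_{l\le j}k_l/k_j\le C\epsilon^{1/4}M_j.
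\end{equation*}

Every $t\in[0,1]$ is within $2/n$ of some $t_i$, so \eqref{s:master} gives (a). For $t\le1/2$ we may take $i\le n/2$. If $h'=h_{j+1}$, at least a third of the mass of $\nu$ then lies between $1/T_i$ and $k_{j+1}$. This takes at least $c/\epsilon$ octaves, so $1/T_i\le\epsilon k_{j+1}\le2\epsilon a/\delta_{j+1}$. Now \eqref{s:master} gives (b).

For $j=0$, replace \eqref{s:master} by the inequality $0\le Z_T\le1+Y_T[h]$, which holds on $\cC$, and omit all terms involving $T_0$. Every octave now has $\nu$-mass at most $\epsilon(1+g^2)/g^2$, and the rest is unchanged.
\end{proof}

Put $\gamma=\epsilon^{1/24}$. By Markov's inequality, $\P(\Delta\ge\gamma a\mid h_j)\le C\gamma^2$.

\begin{lemma}
\label{lem:4}
If $\epsilon$ is small enough, then $M_j\le C$ for every admissible $j$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:3} with $h'=h_{j+1}$. If $w_{j+1}\le\delta_{j+1}/\sqrt\epsilon$ and $\Delta<\gamma a$, then (b) gives
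\begin{equation*}
\min_{t\le1/2}W_t\ge-(z+D)/a-2\gamma.
\end{equation*}
By the reflection principle, this has conditional probability at most $C[(z+D)/a+\gamma]$. If $w_{j+1}>\delta_{j+1}/\sqrt\epsilon$, then $\chi_{j+1}\le\exp(-1/\sqrt\epsilon)\le\gamma$. Hence
\begin{equation*}
\E(\chi_{j+1}\mid h_j)\le Cz/a+C(D/a+\gamma).
\end{equation*}
On the other hand, $\chi_{j+1}\le\exp(-2w_{j+1}/\delta_j)=\chi_j^2\exp(2N_0/\delta_j)$. So \eqref{s:N} gives $\E(\chi_{j+1}\mid h_j)\le2\chi_j^2$. We combine the two bounds by means of $\min(x+y,y')\le x+\sqrt{yy'}$, and then use the Cauchy--Schwarz inequality:
\begin{equation*}
\E\chi_{j+1}\le\frac Ca+C(\E\chi_j)^{1/2}\left[\frac{\E(\chi_jD)}a+\gamma\E\chi_j\right]^{1/2}\le C2^{-j}(1+\gamma^{1/2}M_j).
\end{equation*}
For small $\epsilon$, this gives $2^{j+1}\E\chi_{j+1}\le C+M_j/2$. Since $M_1\le2$, induction completes the proof.
\end{proof}

To prove Theorem~\ref{thm:2}, take any sequence of surfaces with $\epsilon\to0$. We must show that the relative error tends to $0$. After passing to a subsequence, $g$ converges in $[0,\infty]$.

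Suppose first that $g\to0$. Put $Y=\Lambda h(0)$, which has variance $g^2$. Since $\sigma\le(1+Y)_+$ and $\E\sigma=1$, we have $\E|\sigma-1-Y|\le2\E(1+Y)_-=o(g)$. So $(\sigma-1)/g$ is asymptotically standard normal, and $A\to1$. The claim follows in this case.

In the other cases we apply Lemma~\ref{lem:3} with $h'=h$. If $g$ has a finite positive limit, take $j=0$. If $g\to\infty$, fix a small $\rho>0$ and choose $j$ with $2^j\le\rho g<2^{j+1}$. In both cases $a\E\chi_j$ stays bounded, by Lemma~\ref{lem:4}. Put
\begin{equation*}
\mathcal N=\{\chi_j\ge\exp(-1)\},\qquad \mathcal B=\cC\setminus(\mathcal N\cap\{\Delta<\gamma a\}).
\end{equation*}
We claim that $\P(\mathcal B\mid h_j)\le C\gamma^2\chi_j^2$. On $\mathcal N$, this is the bound on $\Delta$. Off $\mathcal N$, contact requires $N_0=w_j>\delta_j$. By \eqref{s:N}, this has conditional probability at most $\exp[-w_j^2/(32\epsilon\delta_j^2)]\le C\gamma^2\chi_j^2$. The claim, property (a) and the Cauchy--Schwarz inequality give
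\begin{equation}
\E(\sigma;\mathcal B)+a\P(\mathcal B)\le C\gamma\E[\chi_j(z+D+a)]\to0.
\label{s:bad}
\end{equation}

For $x\ge0$ define the absorbed endpoint
\begin{equation*}
\Pi(x)=(x+aW_1)\,1\Big(x+a\min_{t\le1}W_t>0\Big).
\end{equation*}
Then $\E\Pi(x)=x$ and $\P[\Pi(x)>s]=F_a(x,s)$. Put $\tilde z=z+(D+\gamma a)1_{\mathcal N}$. It is independent of $W$, and $\E(\tilde z-z)\le C\E[\chi_j(D+\gamma a)]\to0$. On $\cC\setminus\mathcal B$, property (a) gives $\Pi(\tilde z)>0$ and $\sigma\le\Pi(\tilde z)$. By \eqref{s:bad}, $\E[\sigma-\Pi(\tilde z)]_+\to0$. But $\E\sigma=1$ and $\E\Pi(\tilde z)\to1$. Therefore
\begin{equation}
\E|\sigma-\Pi(\tilde z)|\to0,\qquad A\le\P[\Pi(\tilde z)>0]+o(1/a).
\label{s:L1}
\end{equation}

We have $|\partial_xF_a|\le1/a$ and $|\partial_sF_a|\le Cx/a^2$. So $\P[\Pi(\tilde z)>s]=\E F_a(z,s)+o(1/a)$ uniformly in $s\ge0$, and $\E F_a(z,\cdot)$ is $Ca^{-2}$-Lipschitz. For fixed $\lambda>0$, \eqref{s:L1} gives $\P[|\sigma-\Pi(\tilde z)|>\lambda a]=o(1/a)$. Compare $\{\sigma>s\}$ with $\{\Pi(\tilde z)>s\pm\lambda a\}$, using the upper bound $\P(\sigma>s)\le A$ when $s<\lambda a$. Letting $\lambda\to0$, we obtain
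\begin{equation}
|A-\E F_a(z,0)|+\sup_{s\ge0}|\P(\sigma>s)-\E F_a(z,s)|=o(1/a).
\label{s:final}
\end{equation}

If $j=0$, then $z=1$, $a=g$ and $A_P$ is bounded below, so \eqref{s:final} is the claim. If $g\to\infty$, then $a=g[1+O(\rho^2)]$ and $\E z^2\le C\rho g$. With $\phi=\Phi'$, we have $F_a(x,s)=2(x/a)\phi(s/a)+O(x^2/a^2)$. Hence, uniformly in $s$,
\begin{equation*}
g\,\E F_a(z,s)=2\phi(s/g)+O(\rho),\qquad gF_g(1,s)=2\phi(s/g)+o(1).
\end{equation*}
In particular $gA_P\to\sqrt{2/\pi}$. By \eqref{s:final}, the relative error is at most $C\rho+o(1)$. Since $\rho$ is arbitrary, Theorem~\ref{thm:2} follows.\qed

\end{document}
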